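\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pd}{\partial}
\newcommand{\Lap}{\boldsymbol{\Delta}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

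\title{Blowup for defocusing wave equations with any odd power in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the real scalar wave equation with a defocusing power nonlinearity. For every odd power $p\geq3$ and in all sufficiently large space dimensions, we construct smooth compactly supported data whose evolution breaks down in finite time. This includes the defocusing cubic wave and Klein--Gordon equations. The singularity comes from a smooth, non-radial, discretely self-similar solution which is stable up to finitely many directions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study singularity formation for the defocusing semilinear wave equation
\begin{equation}
\label{NLW}
(-\pd_t^2+\Delta_x)\psi(t,x)=m\psi(t,x)+\psi(t,x)^p
\end{equation}
for $\psi:\RR^{1,d}\to\RR$, where $p\geq3$ is an odd integer and $m\in\RR$. The main case is $m=0$. The rescaling
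\begin{equation}
\label{Scaling}
\psi^\lambda(t,x)=\lambda^{-s_p}\psi\big(\tfrac t\lambda,\tfrac x\lambda\big)\,,\qquad s_p=\frac2{p-1}\,,
\end{equation}
maps solutions to solutions and replaces $m$ by $\lambda^{-2}m$. For $m=0$, the conserved energy
\begin{equation*}
E[\psi]=\int_{\RR^d}\Big(\frac12|\pd_t\psi|^2+\frac12|\nabla\psi|^2+\frac1{p+1}\psi^{p+1}\Big)\dd x
\end{equation*}
is positive and satisfies $E[\psi^\lambda]=\lambda^{d-2-2s_p}E[\psi]$. In the energy-subcritical and energy-critical cases $d\leq2+2s_p$, data of finite energy have global solutions, see \cite{Jor,GV,Str,Gri,SS}. In the energy-supercritical case $d>2+2s_p$, the energy gives no control at small scales, and it is a long-standing problem whether smooth solutions stay smooth. The basic example is the cubic equation, which is supercritical for $d\geq5$.
\par\medskip
T.~Tao \cite{Tao1} showed that blowup occurs for certain systems with a specially designed positive potential. For the pure power nonlinearity, F.~Shao, D.~Wei and Z.~Zhang \cite{SWZ1} constructed complex-valued blowup solutions for odd $p\geq29$ if $d=4$ and odd $p\geq17$ if $d\geq5$. T.~Buckmaster and J.~Chen \cite{BC} reached $p=7$ in $d=4$, again for complex-valued solutions. Very recently, Shao, Wei and Zhang \cite{SWZ2} obtained real-valued blowup for all $d\geq4$ and all sufficiently large odd $p$. These three results rest on imploding solutions of the relativistic Euler equations.
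\par\medskip
To our knowledge, this leaves the cubic and the quintic equation open in every supercritical dimension, for real as well as for complex fields. Theorem \ref{Main} below shows that global regularity fails for every odd power once the dimension is large.

\subsection{Statement of the blowup theorem}
For $T>0$ and $R\geq1$ we denote the extended past light cone of the point $(T,0)$ by
\begin{equation*}
\Omega^{1,d}_R(T)=\{(t,x)\in\RR^{1,d}\mid 0\leq t<T,\ |x|\leq R(T-t)\}\,.
\end{equation*}
\begin{theorem}
\label{Main}
Let $p\geq3$ be odd. There is a $d_p\in\NN$ such that for all $d\geq d_p$ and all $m\in\RR$ there are real-valued $f,g\in C_c^\infty(\RR^d)$ and $T>0$ with the following property. Eq.~\eqref{NLW} with data $(\psi,\pd_t\psi)|_{t=0}=(f,g)$ has a unique solution $\psi\in C^\infty(\Omega^{1,d}_1(T))$, and
\begin{equation*}
0<\limsup_{t\nearrow T}\,(T-t)^{s_p}\|\psi(t,\,.\,)\|_{L^\infty(\BB^d_{T-t})}<\infty\,.
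\end{equation*}
In particular, these data have no $C^2$ solution on $[0,T]\times\RR^d$.
\end{theorem}
The singularity is described by the next theorem, in which $\fH^r=H^r(\BB^d_R)\times H^{r-1}(\BB^d_R)$ and all functions are real-valued.
\begin{theorem}
\label{Profile}
Let $p\geq3$ be odd and $R\geq1$. There are $d_{p,R}\in\NN$ and $\tau_0>0$ such that the following holds for all $d\geq d_{p,R}$.
\begin{enumerate}[label=(\roman*),itemsep=.5em]
\item There is a $v\in C^\infty(\RR\times\overline{\BB^d_R})$, not identically zero on $\RR\times\BB^d_1$, with $v(\tau+\tau_0,\xi)=-v(\tau,\xi)$, such that
\begin{equation*}
\psi^*(t,x)=(1-t)^{-s_p}\,v\Big(\log\tfrac1{1-t},\tfrac x{1-t}\Big)
\end{equation*}
solves Eq.~\eqref{NLW} with $m=0$ in $\Omega^{1,d}_R(1)$.
\item Let $r>\frac d2$ be an integer. There are $\delta,\eta>0$ and a decomposition $\fH^r=\mathfrak S\oplus\mathfrak U$ into closed subspaces, with $\mathfrak U\subset C^\infty(\overline{\BB^d_R})^2$ finite-dimensional, with the following property. For all $\mathbf f\in\mathfrak S$ and $m\in\RR$ with $\|\mathbf f\|_{\fH^r}+|m|\leq\delta$ there is an $\mathbf h\in\mathfrak U$, depending Lipschitz continuously on $\mathbf f$, such that the solution $\psi$ of Eq.~\eqref{NLW} with data $(\psi^*,\pd_t\psi^*)|_{t=0}+\mathbf f+\mathbf h$ exists in $\Omega^{1,d}_R(1)$ and
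\begin{equation*}
\sum_{j=0}^1(1-t)^{s_p+j}\big\|(\pd_t^j\psi-\pd_t^j\psi^*)(t,(1-t)\,.\,)\big\|_{H^{r-j}(\BB^d_R)}\lesssim(1-t)^\eta\big(\|\mathbf f\|_{\fH^r}+|m|\big)\,.
\end{equation*}
If $\mathbf f$ is smooth, then so is $\psi$.
\end{enumerate}
\end{theorem}
\begin{remark}
Real solutions also solve the complex-valued and the vector-valued equation with nonlinearity $|\psi|^{p-1}\psi$. Theorem \ref{Main} therefore applies to these equations too.
\end{remark}
\begin{remark}
The dimension $d_p$ that the proof produces is very large, and we do not compute it. Low dimensions, such as $d=5$ for the cubic equation, are not covered. For large $p$, the result of \cite{SWZ2} is much stronger in this respect.
\end{remark}
\begin{remark}
We do not determine the dimension of $\mathfrak U$ and do not claim that the blowup is generic. Moreover, Theorem \ref{Main} only bounds the lifespan from above. It does not exclude an earlier singularity outside the light cone.
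\end{remark}

\subsection{Overview of related research}
A large part of the literature on supercritical defocusing wave equations is conditional and shows that solutions with bounded critical Sobolev norm are global and scatter. We refer to C.~Kenig and F.~Merle \cite{KM} and R.~Killip and M.~Visan \cite{KV} for $d=3$, and to A.~Bulut \cite{Bul} for the cubic equation in $d\geq6$. By Theorem \ref{Main}, the a priori bound in \cite{Bul} cannot be dropped in high dimensions.
\par\medskip
The route from fluid implosion to defocusing blowup was discovered by F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS} for the Schr\"odinger equation. For that equation, the recent preprint \cite{OAI} gives stable self-similar blowup in twelve dimensions for a large power. Discretely self-similar blowup occurs in Tao's system \cite{Tao1} and in the wave maps type model of I.~Glogi\'c, D.~Hilditch and D.~Wallauch \cite{GHW}. Tao \cite{Tao2} also used high dimensions to build a cascade from scale to scale for wave systems with a tailored smooth nonlinearity.
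\par\medskip
For the stable manifold and the mass term we use the stability theory in similarity coordinates of R.~Donninger and B.~Sch\"orkhuber \cite{DS}, in the form given by M.~Ostermann \cite{Ost} for the focusing equation in all dimensions and in extended light cones. Two further ideas are borrowed. The first is that the radial Laplacian turns into a first-order operator as $d\to\infty$, see \cite{Dav}. The second comes from hydrodynamic stability: a weak nonlinearity can sustain itself by recycling the large transient growth of a stable, non-normal linear flow \cite{TTRD}.

\subsection{Outline of the blowup problem}
In the similarity coordinates $t=1-\ee^{-\tau}$, $x=\ee^{-\tau}\xi$, the free wave flow has a generator $\mathbf L$. The key to \cite{Ost} is the commutation relation
\begin{equation}
\label{Comm}
\pd_{\xi^i}\mathbf L=(\mathbf L-\mathbf I)\pd_{\xi^i}\,,
\end{equation}
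see \cite[Lemma 2.4]{Ost}. Each derivative improves the growth rate by one, and so the free flow decays in high Sobolev norms on any ball. The free wave operator therefore has an inverse $G$ on smooth $\tau$-periodic functions, and we have to solve $v=-G(v^p)$.
\par\medskip
We work at the level of Taylor coefficients at $\xi=0$, where the wave operator is triangular with a diagonal that is shifted by the degree, much like the shift in \eqref{Comm}. Explicitly, if $M$ is a homogeneous polynomial of degree $N$ and $\lambda\in\CC$, then
\begin{equation}
\label{Triangular}
(\pd_t^2-\Delta_x)\big[(1-t)^{-\lambda}M(\xi)\big]=(1-t)^{-\lambda-2}\big[(\lambda+N)(\lambda+N+1)M-\Delta M\big](\xi)\,.
\end{equation}
At high degree the diagonal dominates, which resembles the dissipativity of \cite{Ost}. In high dimensions, however, there is a range of degrees in which the Laplacian dominates, and descending through it amplifies enormously. The proof exploits this in four steps.
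\begin{itemize}[itemsep=.7em,topsep=.7em]
\item\textbf{\emph{The algebraic part.}} We work in a symmetry class whose lowest polynomial $z$ is harmonic of large degree $\ell$. With $y$ a multiple of $|\xi|^2/d$, the Laplacian converges as $d\to\infty$ to a combination of $\pd_y$ and $y^{\ell-1}\pd_z^2$, in a Banach algebra of power series that does not depend on $d$.
\item\textbf{\emph{The free part.}} As $\ell\to\infty$, the normalized operator $G$ is close to an operator of finite rank. It reads off the source near degree $(p+1)\ell$ and returns a Gaussian packet of Taylor coefficients near degree $(p+1)\ell/p$. The $p$-th power moves this packet back to degree $(p+1)\ell$.
\item\textbf{\emph{The nonlinear part.}} One such cycle delays the signal by $\log p$ in $\tau$. We choose the frequency so that the delay reverses the sign, which cancels the defocusing sign. Schauder's theorem then gives the profile $v$.
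\item\textbf{\emph{The stability part.}} The semigroup of \cite{Ost} and a Lyapunov--Perron argument for the period map yield the stable manifold and allow for the mass term.
\end{itemize}

\subsection{Notation}
The open ball of radius $R$ about the origin of $\RR^d$ is $\BB^d_R$. We write $a\lesssim b$ if $a\leq Cb$. In Sections \ref{SecAlg}--\ref{SecFix} and in the appendix, such constants and the small constant $c>0$ depend only on $p$ unless stated otherwise. There, $p\geq3$ is a fixed odd integer, $\ell$ is a large multiple of $2p$, and
\begin{equation*}
A=\frac{2(p+1)^2}p\,,\qquad K=8A\,,\qquad b=\frac{2(p-1)}{p+1}\,,\qquad\sigma=\frac p{p^2-1}\leq\frac38\,.
\end{equation*}

\section{The wave operator in high dimensions}
\label{SecAlg}
We first set up a formal model and then show that it approximates the wave operator in a large dimension.

\subsection{Functional setting}
The profile will be a power series in the following variables.
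\begin{definition}
For each integer $q\geq0$ and each even $n\geq\max\{q\ell,2\}$, let $w_{q,n}$ be an indeterminate. We assign to it the degree $n$ and the parity of $q$, and extend degree and parity additively to monomials. We put
\begin{equation*}
y=w_{0,2}\,,\qquad z=w_{1,\ell}\,.
\end{equation*}
Let $\fA$ be the Banach algebra of formal series
\begin{equation*}
f=\sum_{k\in\ZZ}\sum_Mf_{k,M}\,\ee^{\ii k\theta}M\,,\qquad\|f\|=\sum_{k,M}|f_{k,M}|<\infty\,,
\end{equation*}
where $M$ runs over the monomials. We call $f$ \emph{real} if $f_{-k,M}=\overline{f_{k,M}}$. Let $\fX\subset\fA$ consist of the series that contain only odd $k$ and odd $M$, and let $\fX'\subset\fX$ consist of those that contain only monomials of degree at least $3\ell$.
\end{definition}
There are finitely many monomials of each degree, and odd monomials have degree at least $\ell$. Hence a product of $p$ elements of $\fX$ lies in $\fX'$. Every odd monomial has a unique factorization
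\begin{equation}
\label{Base}
M=\mu z^{2j}y^n\,,
\end{equation}
where $\mu$ is divisible neither by $y$ nor by $z^2$. We call $\mu$ the \emph{base} of $M$ and put $a(\mu)=\deg\mu-\ell$. Then $a(z)=0$, and $a(\mu)\geq2$ for all other bases.
\begin{definition}
Let $\omega>0$. We define the diagonal operator $D$ and the model Laplacian $\Lap_0$ by
\begin{gather*}
D(\ee^{\ii k\theta}M)=D_{k,\deg M}\,\ee^{\ii k\theta}M\,,\qquad D_{k,N}=(s_p+\ii k\omega+N)(s_p+\ii k\omega+N+1)\,,\\
\Lap_0=A\ell\Big(\pd_y+\frac\ell Ky^{\ell-1}\pd_z^2\Big)\,.
\end{gather*}
\end{definition}
The operator $\Lap_0$ lowers the degree by two and preserves the base. It obeys different bounds at low and at high degree.
\begin{lemma}
\label{Step}
Let $M$ be an odd monomial of degree $N=\ell+2\nu$ with base $\mu$. Then
\begin{equation*}
\|\Lap_0M\|\leq
\begin{cases}
A\ell\big(\nu-\frac12a(\mu)\big)&\text{if }N\leq K\ell/2\,,\\
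\frac14N^2&\text{if }N>K\ell/2\,.
\end{cases}
\end{equation*}
\end{lemma}
\begin{proof}
Write $M$ as in \eqref{Base} and let $e\in\{2j,2j+1\}$ be its total exponent of $z$. Then $\|\Lap_0M\|=A\ell(n+\ell e(e-1)/K)$ and $e\leq N/\ell$. In the first case $e(e-1)\leq2je\leq jK$, and $n+j\ell=\nu-\frac12a(\mu)$. In the second case both $n\leq N/2$ and $\ell e^2/K$ are at most $N^2/(K\ell)$, and $2A/K=\frac14$.
\end{proof}

\subsection{Realization by polynomials}
We realize the indeterminates as normalized sums over many orthogonal planes.
\begin{proposition}
\label{Realization}
Let $\ell$, $R\geq1$ and $\varepsilon>0$ be given. There are $d\in\NN$, real homogeneous polynomials $w_{q,n}(\xi)$ of degree $n$ on $\RR^d$, and a linear operator $\Lap$ on formal polynomials, such that for all monomials $M$:
\begin{enumerate}[label=(\roman*)]
\item $\Lap$ preserves parity, lowers the degree by two, and $(\Lap M)(\xi)=\Delta_\xi[M(\xi)]$;
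\item $\|(\Lap-\Lap_0)M\|\leq\varepsilon(\deg M)^2$;
\item $|M(\xi)|\leq1$ for all $\xi\in\CC^d$ with $|\xi|\leq R+1$, and $z(\xi)\not\equiv0$.
\end{enumerate}
\end{proposition}
\begin{proof}
In this proof, implicit constants may depend on $\ell$. Let $\Lambda\geq2R+2$ be a large integer, $B=\Lambda^{6\ell}$ and $d=2B$. With polar coordinates $(\rho_j,\varphi_j)$ on the $j$-th factor of $\RR^d=(\RR^2)^B$, consider the polynomials
\begin{equation*}
P_{q,n}=\sum_{j=1}^B\rho_j^n\cos(q\ell\varphi_j)\,,\qquad P_{0,0}=B\,.
\end{equation*}
Writing $\langle f,g\rangle=\nabla f\cdot\nabla g$, we have
\begin{align}
\label{PowerSums}
\begin{split}
\Delta P_{q,n}&=(n^2-q^2\ell^2)P_{q,n-2}\,,\\
\langle P_{q,n},P_{q',n'}\rangle&=\tfrac12(nn'-qq'\ell^2)P_{q+q',n+n'-2}+\tfrac12(nn'+qq'\ell^2)P_{|q-q'|,n+n'-2}\,.
\end{split}
\end{align}
Whenever a pair of indices on the right does not define a polynomial, its coefficient vanishes. Put $c_0=A\ell/4$ and define $c_1>0$ by $c_1^2(\ell-1)!\,c_0^{1-\ell}=A/K$. We define the polynomials $w_{q,n}(\xi)$ through
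\begin{equation}
\label{Change}
\begin{aligned}
P_{0,2}&=By/c_0\,,\\
P_{0,2i}&=B\big(i!\,(y/c_0)^i+\Lambda^{i-\ell}w_{0,2i}\big)&&\text{for }2\leq i<\ell\,,\\
P_{0,2i}&=B\Lambda^{2i+1-2\ell}w_{0,2i}&&\text{for }i\geq\ell\,,\\
P_{1,\ell}&=B^{1/2}z/c_1\,,\\
P_{q,n}&=B^{1/2}\Lambda^{n-\ell}w_{q,n}&&\text{for }q\geq1\,,\ (q,n)\neq(1,\ell)\,.
\end{aligned}
\end{equation}
This is also an invertible change of formal variables. Thus \eqref{PowerSums} and the chain rule define a formal bracket and a formal operator
\begin{equation}
\label{Chain}
\Lap=\sum_w(\Lap w)\,\pd_w+\sum_{w,w'}\langle w,w'\rangle\,\pd_w\pd_{w'}
\end{equation}
with property (i). We compare its coefficients with those of $\Lap_0$.
\par\medskip
\emph{First-order coefficients.} We have $\Lap y=A\ell$ and $\Lap z=0$. For the variables in the third and the fifth line of \eqref{Change}, we read off $\|\Lap w_{q,n}\|\lesssim n^2\Lambda^{-1}$. For the second line put $Y_i=P_{0,2i}/B$. Since $\langle Y_1,Y_1\rangle=4Y_1/B$,
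\begin{equation*}
\Lap\big(Y_i-i!\,Y_1^i\big)=4i^2\big(Y_{i-1}-(i-1)!\,Y_1^{i-1}\big)-4i(i-1)\,i!\,B^{-1}Y_1^{i-1}\,.
\end{equation*}
The first term on the right vanishes for $i=2$. Hence $\|\Lap w_{0,2i}\|\lesssim\Lambda^{-1}+\Lambda^\ell B^{-1}\lesssim\Lambda^{-1}$ for $2\leq i<\ell$.
\par\medskip
\emph{Brackets with $q,q'\geq1$.} By the choice of $c_1$,
\begin{equation*}
\langle z,z\rangle=c_1^2\ell^2Y_{\ell-1}=\frac{A\ell^2}Ky^{\ell-1}+c_1^2\ell^2\Lambda^{-1}w_{0,2\ell-2}\,.
\end{equation*}
For any other pair, $n+n'-2\geq2\ell$. Then $\|P_{0,n+n'-2}\|=B\Lambda^{n+n'-1-2\ell}$, and therefore
\begin{equation*}
\|\langle w_{q,n},w_{q',n'}\rangle\|\lesssim nn'B^{-1}\Lambda^{2\ell-n-n'}\big(B\Lambda^{n+n'-1-2\ell}+B^{1/2}\Lambda^{n+n'-2-\ell}\big)\lesssim nn'\Lambda^{-1}\,.
\end{equation*}
\par\medskip
\emph{Brackets with $q=0$.} Put $\bar P_{0,n}=B^{-1}\Lambda^{-n}P_{0,n}$, and $\bar P_{q,n}=B^{-1/2}\Lambda^{-n}P_{q,n}$ for $q\geq1$. Then $\|\bar P_{q,n}\|\lesssim1$ and
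\begin{equation*}
\langle\bar P_{0,n},\bar P_{q',n'}\rangle=nn'B^{-1}\Lambda^{-2}\bar P_{q',n+n'-2}\,.
\end{equation*}
Each $w_{q,n}$ is a multiple of $\bar P_{q,n}$ or, in the second line of \eqref{Change}, of $\bar P_{0,2i}-i!\,\bar P_{0,2}^i$, with a factor of size $O(\Lambda^{2\ell})$. It follows that $\|\langle w_{0,n},w_{q',n'}\rangle\|\lesssim nn'\Lambda^{4\ell}B^{-1}\leq nn'\Lambda^{-1}$.
\par\medskip
For $M=\prod_ww^{e_w}$, these bounds and \eqref{Chain} give
\begin{equation*}
\|(\Lap-\Lap_0)M\|\lesssim\Lambda^{-1}\Big(\sum_we_w(\deg w)^2+\Big(\sum_we_w\deg w\Big)^2\Big)\leq2\Lambda^{-1}(\deg M)^2\,.
\end{equation*}
So (ii) holds for large $\Lambda$. Finally, $\rho^n\cos(q\ell\varphi)$ is the mean of two products of $n$ factors $\xi^1\pm\ii\xi^2$. Hence $|P_{q,n}(\xi)|\leq(2|\xi|)^n$ on $\CC^d$ for $n\geq2$. For $|\xi|\leq R+1$ we get $|\bar P_{q,n}(\xi)|\leq B^{-1/2}$ and $|w_{q,n}(\xi)|\lesssim\Lambda^{-\ell}$. This gives (iii) for large $\Lambda$.
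\end{proof}

\subsection{Inversion of the wave operator}
By \eqref{Triangular}, the operator $D-\Lap$ represents $\pd_t^2-\Delta_x$ when $\theta=\omega\tau$. The dominance of the diagonal at high degree makes it invertible.
\begin{proposition}
\label{Inverse}
Fix $\ell$ and a compact interval $I\subset(0,\infty)$. For $\omega\in I$ the series
\begin{equation}
\label{Neumann}
G_0=\sum_{j\geq0}(D^{-1}\Lap_0)^jD^{-1}
\end{equation}
defines a compact operator on $\fX$. If $\Lap$ is as in Proposition \ref{Realization} with $\varepsilon$ small enough, there is a compact operator $G$ on $\fX$ such that $DG$ is bounded and
\begin{equation*}
(D-\Lap)G=1\,,\qquad\|G-G_0\|\leq C_\ell\,\varepsilon\,.
\end{equation*}
Both operators preserve the Fourier index $k$, map real series to real series, and are norm continuous in $\omega\in I$.
\end{proposition}
\begin{proof}
We have $|D_{k,N}|\geq N^2+k^2\omega^2$ and $|\pd_\omega D_{k,N}|\leq2|D_{k,N}|/\omega$. Hence $D^{-1}$ is compact, and $D^{-1}$, $\Lap_0D^{-1}$, $\Lap D^{-1}$ are bounded and norm continuous in $\omega$. By Lemma \ref{Step}, $\Lap_0D^{-1}$ has norm at most $\frac14$ on each degree above $K\ell/2$. As it lowers the degree, $\|(\Lap_0D^{-1})^j\|\leq C_\ell4^{-j}$. So $DG_0=\sum_j(\Lap_0D^{-1})^j$ converges uniformly in $\omega$, and $(D-\Lap_0)G_0=1$. Moreover $\|(\Lap-\Lap_0)G_0\|\leq\varepsilon\|DG_0\|$, and we put $G=G_0(1-(\Lap-\Lap_0)G_0)^{-1}$.
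\end{proof}

\section{Amplification by the free wave evolution}
\label{SecFree}
We now describe $G_0$ on $\fX'$ as $\ell\to\infty$. Throughout this section, $\kappa\geq1$ is fixed and
\begin{equation}
\label{Window}
\kappa\sqrt\ell\leq\omega\leq\kappa\sqrt\ell+9\,.
\end{equation}

\subsection{Bounds for the inverse}
The size of $G_0$ is governed by the Taylor coefficients of the formal free wave with base $z$ and frequency zero.
\begin{definition}
\label{Weights}
We put
\begin{equation*}
\gamma_n=\frac{\Gamma(s_p+\ell+2n)}{n!\,(A\ell)^n}\,,\qquad n_-=\frac\ell{2p}\,,\qquad n_+=\frac{p\ell}2\,,\qquad n_K=\Big\lfloor\frac{(K-2)\ell}4\Big\rfloor\,.
\end{equation*}
Let $\tilde\gamma_n=\gamma_n$ for $n\leq n_K$ and $\tilde\gamma_n=2^{n-n_K}\gamma_{n_K}$ for $n>n_K$. With $S=\sum_{n\leq\ell/2}\gamma_n$, we define the gain $\cN$ and, for $0\leq n\leq\ell/2$, probabilities $\pi_n$ and points $X_n$ by
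\begin{equation*}
\cN=\frac S{(p+1)^2\ell^2\,\gamma_{n_+}}\,,\qquad\pi_n=\frac{\gamma_n}S\,,\qquad X_n=\frac{n-n_-}{\sqrt\ell}\,.
\end{equation*}
\end{definition}
The sequence $\gamma_n$ has a peak near $n_-$ and a trough near $n_+$, see Lemma \ref{WeightLemma}. The constant $A$ was chosen so that the corresponding degrees $\ell+2n_-=(p+1)\ell/p$ and $\ell+2n_+=(p+1)\ell$ have ratio $p$. Let $\Pi$ be the projection of $\fX$ onto the monomials of degree at most $2\ell$.
\begin{lemma}
\label{Bounds}
Let $\ee^{\ii k\theta}M\in\fX'$ and let $\mu$ be the base of $M$. Then
\begin{equation*}
\|\Pi G_0(\ee^{\ii k\theta}M)\|\lesssim k^{-2}\ee^{-a(\mu)/4}\cN\,,\qquad\|(1-\Pi)G_0(\ee^{\ii k\theta}M)\|\lesssim\ell^2\ee^{-c\ell}\cN\,.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\deg M=N'=\ell+2\nu'$, so that $\nu'\geq\ell$. We have
\begin{equation*}
\frac{\gamma_{\nu-1}}{\gamma_\nu}=\frac{A\ell\nu}{D_{0,\ell+2\nu-2}}\qquad\text{and}\qquad|D_{k,N}|\geq D_{0,N}\geq N^2\,.
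\end{equation*}
By Lemma \ref{Step}, $D^{-1}\Lap_0$ therefore has norm at most $\tilde\gamma_{\nu-1}/\tilde\gamma_\nu$ on degree $\ell+2\nu$, for every $\nu\geq1$. So the part of degree $\ell+2\nu$ of $G_0(\ee^{\ii k\theta}M)$ vanishes for $\nu>\nu'$, and otherwise has norm at most
\begin{equation}
\label{Majorant}
\frac{\tilde\gamma_\nu}{\tilde\gamma_{\nu'}\,N'^2}\,.
\end{equation}
\par
Let $\nu\leq\ell/2$. Then the descent from $N'$ contains the $\ell/2$ steps from degree $3\ell$ to degree $2\ell$. In each of them Lemma \ref{Step} gains a factor $\ee^{-a(\mu)/(2\ell)}$, and the diagonal entry satisfies $|D_{k,N}|\geq D_{0,N}(1+k^2\omega^2/(9\ell^2))$. Since $\omega^2\geq\ell$, Bernoulli's inequality improves \eqref{Majorant} by the factor $18k^{-2}\ee^{-a(\mu)/4}$. We have $N'\geq3\ell$, and $\tilde\gamma_{\nu'}\gtrsim\gamma_{n_+}$ by Lemma \ref{WeightLemma}(ii). Summation over $\nu\leq\ell/2$ gives the first bound.
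\par
For $\ell/2<\nu\leq\nu'$, parts (i) and (ii) of Lemma \ref{WeightLemma} give
\begin{equation*}
\tilde\gamma_\nu/\tilde\gamma_{\nu'}\lesssim\gamma_{\ell/2}/\gamma_{n_+}\lesssim\ee^{-c\ell}\gamma_{n_-}/\gamma_{n_+}\lesssim\ell^2\ee^{-c\ell}\cN\,.
\end{equation*}
There are at most $N'$ such $\nu$, so \eqref{Majorant} yields the second bound.
\end{proof}

\subsection{Approximation by an operator of finite rank}
By Lemma \ref{Bounds}, only boundedly many frequencies and bases matter. Each of them carries a single wave packet.
\begin{definition}
For $J\in\NN$ and $\ell>J$, let $\cI$ be the set of pairs $(k,\mu)$ of an odd integer with $|k|\leq J$ and a base with $a(\mu)\leq J$. We put
\begin{equation*}
\tilde\kappa=\frac{2\kappa}{p+1}\,,\qquad E_k=\ee^{\ii k\theta}\sum_{n\leq\ell/2}\pi_n\,\ee^{\ii kp\tilde\kappa X_n}y^n\,.
\end{equation*}
\end{definition}
Note that $\|E_k\|=1$ and that $E_{-k}$ is the conjugate of $E_k$. A base occurring in $\cI$ is the product of exactly one odd variable $w_{1,n}$ with $n\leq\ell+J$ and of variables $w_{0,n}$ of total degree at most $J$. So the cardinality of $\cI$ is bounded in terms of $J$. From now on, $o(1)$ refers to the limit $\ell\to\infty$ with $p,\kappa,J$ fixed, uniformly for $\omega$ in the range \eqref{Window}.
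\begin{proposition}
\label{FiniteRank}
There is a $C_0>0$, depending only on $p$, such that for all large $\ell$ there are linear functionals $\Phi_{k,\mu}$ on $\fX'$, $(k,\mu)\in\cI$, with the following properties.
\begin{enumerate}[label=(\roman*),itemsep=.5em]
\item They are norm continuous in $\omega$, and $\Phi_{-k,\mu}(g)=\overline{\Phi_{k,\mu}(g)}$ for real $g$. For all $g\in\fX'$,
\begin{equation*}
\sum_\cI|\Phi_{k,\mu}(g)|\leq C_0\|g\|\,,\qquad\Big\|\cN^{-1}G_0g-\sum_\cI\Phi_{k,\mu}(g)E_k\mu\Big\|\leq\big(C_0J^{-2}+o(1)\big)\|g\|\,.
\end{equation*}
\item The coefficient of $\ee^{\ii\theta}z$ in $G_0g$ has modulus at least $c_\ell|\Phi_{1,z}(g)|$, where $c_\ell>0$ is independent of $g$ and $\omega$.
\item Let $(k_i,\mu_i)\in\cI$ for $i=1,\ldots,p$, and let $(k,\mu)\in\cI$. If $k=\sum_ik_i$ and $\mu$ is the base of $\prod_i\mu_i$, then
\begin{equation*}
\Phi_{k,\mu}\Big(\prod_{i=1}^pE_{k_i}\mu_i\Big)=c_*\,p^{-\ii k\omega}\,\mathfrak m+o(1)\,,
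\end{equation*}
and otherwise the left-hand side vanishes. Here $c_*>0$ depends only on $p$ and $\kappa$, and
\begin{equation}
\label{Multiplier}
\mathfrak m=\iota\,p^{-a(\mu)}\exp\Big(-\kappa^2\sigma\sum_{i=1}^p(k_i^2-1)-\kappa^2\big(\tfrac12-\sigma\big)(k^2-1)\Big)\,,
\end{equation}
with $\iota=1$ if $z$ divides $\mu$ and $\iota=1/p$ otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{An exact formula.} The operator $H=\exp(y^\ell\pd_z^2/K)$ on polynomials preserves the degree and satisfies $H\Lap_0=A\ell\,\pd_yH$. An odd monomial divisible by $z^2$ has degree at least $3\ell$, so $\Pi H=\Pi$. Hence
\begin{equation*}
\Pi G_0=\Pi\sum_{j\geq0}(A\ell D^{-1}\pd_y)^jD^{-1}H\,.
\end{equation*}
Let $(k,\mu)\in\cI$ and $a=a(\mu)$. Let $M=\mu z^{2j}y^{n'-j\ell}$ have degree $N'=\ell+a+2n'\geq3\ell$, and let $e$ be its total exponent of $z$. Then $HM$ equals $\frac{e!}{j!}K^{-j}\mu y^{n'}$ plus multiples of $\mu z^2$, and the latter do not contribute. Put
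\begin{equation*}
Q(n)=\frac{\Gamma(s_p+\ii k\omega+\ell+a+2n)}{\Gamma(s_p+\ell+2n)}\,.
\end{equation*}
The sequence $u_n=\gamma_nQ(n)$ solves $D_{k,\ell+a+2n}u_n=A\ell(n+1)u_{n+1}$. Consequently,
\begin{equation}
\label{Exact}
\Pi G_0(\ee^{\ii k\theta}M)=\cN\,\chi(k,M)\,\widetilde E_{k,a}\,\mu\,,
\end{equation}
where
\begin{equation*}
\widetilde E_{k,a}=\ee^{\ii k\theta}\sum_{n\leq(\ell-a)/2}\pi_n\frac{Q(n)}{Q(n_-)}y^n\,,\qquad
\chi(k,M)=\frac{e!}{j!\,K^j}\,\frac{\gamma_{n_+}}{\gamma_{n'}}\,\frac{Q(n_-)}{Q(n')}\,\frac{(p+1)^2\ell^2}{D_{k,N'}}\,.
\end{equation*}
We define $\Phi_{k,\mu}(g)=\sum_M\chi(k,M)g_{k,M}$, the sum being over the monomials with base $\mu$. By \eqref{Exact}, the coefficient of $\ee^{\ii k\theta}\mu$ in $G_0g$ is $\cN\pi_0Q(0)Q(n_-)^{-1}\Phi_{k,\mu}(g)$. This proves (ii), as well as the continuity and the symmetry in (i).
\par\medskip
\emph{The packets.} We expand $\log\Gamma$ to second order at $s_p+N$, where $N=\ell+2n$. The increment $a+\ii k\omega$ is $O(\sqrt\ell)$ and the third derivative is $O(N^{-2})$. This gives
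\begin{equation}
\label{Stirling}
Q(n)=N^{a+\ii k\omega}\exp\Big(-\frac{k^2\kappa^2\ell}{2N}\Big)(1+o(1))\,,
\end{equation}
uniformly in $n\geq0$. So $Q(n)/Q(n_-)$ is bounded for $n\leq\ell/2$, independently of $\ell$, and equals $\ee^{\ii kp\tilde\kappa X_n}+o(1)$ for bounded $X_n$. Lemma \ref{WeightLemma}(iv) implies $\|\widetilde E_{k,a}-E_k\|=o(1)$. In particular $\|\widetilde E_{k,a}\|\geq\frac12$ for large $\ell$, and then \eqref{Exact} and Lemma \ref{Bounds} give
\begin{equation}
\label{ChiBound}
|\chi(k,M)|\lesssim1\,.
\end{equation}
This is the first estimate in (i). The second follows from \eqref{Exact} and Lemma \ref{Bounds}, since $k^{-2}\ee^{-a(\mu)/4}\lesssim J^{-2}$ outside of $\cI$.
\par\medskip
\emph{The interaction.} The vanishing statement in (iii) is clear. In the remaining case, $\deg\mu<2\ell$ implies that at most one $\mu_i$ has an odd factor other than $z$. So $\prod_i\mu_i=\mu z^{2j}$ with $j=\frac{p-1}2$ and $e!=\iota\,p!$. The monomials in the product are $M=\mu z^{2j}y^{n_1+\dots+n_p}$. Since $j\ell+pn_-=n_+$, they have
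\begin{equation*}
n'=n_++X\sqrt\ell\,,\qquad X=X_{n_1}+\dots+X_{n_p}\,.
\end{equation*}
For bounded $X$, Lemma \ref{WeightLemma}(iii) and \eqref{Stirling} yield
\begin{equation*}
\chi(k,M)=\frac{\iota\,p!}{j!\,K^j}\,p^{-a-\ii k\omega}\exp\Big(-\frac{p-1}{2(p+1)}\kappa^2k^2-\ii k\tilde\kappa X-\frac b{2p}X^2\Big)+o(1)\,.
\end{equation*}
We have to sum this against $\prod_i\pi_{n_i}\ee^{\ii k_ip\tilde\kappa X_{n_i}}$. By \eqref{ChiBound} and Lemma \ref{WeightLemma}(iv), we may replace the $X_{n_i}$ by independent centred Gaussian variables $Z_i$ of variance $1/(bp)$, up to an error $o(1)$. Since $\sum_i(pk_i-k)=0$, the variables $\sum_i(pk_i-k)Z_i$ and $\sum_iZ_i$ are independent. Therefore
\begin{equation*}
\mathbb E\exp\Big(\ii\tilde\kappa\sum_i(pk_i-k)Z_i-\frac b{2p}\Big(\sum_iZ_i\Big)^2\Big)=\sqrt{\frac p{p+1}}\exp\Big(-\kappa^2\,\frac{p\sum_ik_i^2-k^2}{p^2-1}\Big)\,.
\end{equation*}
As $\frac{p-1}{2(p+1)}-\frac1{p^2-1}=\frac12-\sigma$, we obtain (iii) with
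\begin{equation*}
c_*=\frac{p!}{j!\,K^j}\sqrt{\frac p{p+1}}\exp\Big(-\kappa^2\big(p\sigma+\tfrac12-\sigma\big)\Big)\,.\qedhere
\end{equation*}
\end{proof}

\section{Construction of the blowup profile}
\label{SecFix}
We solve $V=-G(V^p)$ up to a positive factor, which can be scaled away afterwards. The frequency $\omega$ is one of the unknowns.

\subsection{Choice of the parameters}
Put $b_0=\binom p{(p-1)/2}$. This is the largest of $p+1$ binomial coefficients, so $b_0\geq2^p/(p+1)>2^{p-1}/p$. The function $(2+x)^p-2^p$ has derivative $p2^{p-1}$ at zero. Thus we can fix $x_0\in(0,1)$ such that $e_0=(2+x_0)^p-2^p$ satisfies
\begin{equation*}
e_0<\tfrac12b_0\,,\qquad p^{-2}e_0<x_0(b_0-e_0)\,.
\end{equation*}
Then we fix $\kappa\geq1$ large and $e_1>0$ small so that $\ee^{-\kappa^2}\leq p^{-2}$ and
\begin{equation}
\label{Constants}
e_0+e_1\leq\tfrac12b_0\,,\qquad2^p\ee^{-\kappa^2}+p^{-2}e_0+e_1\leq x_0(b_0-e_0-e_1)\,.
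\end{equation}
This determines $c_*$. Next we fix $\delta_0\in(0,1)$ and then $J\geq3$ such that
\begin{equation}
\label{DeltaJ}
c_*^{-1}C_0\,p\,4^{p-1}\delta_0\leq\tfrac12e_1\,,\qquad c_*^{-1}C_0\,4^pJ^{-2}\leq\tfrac12\delta_0\,.
\end{equation}
For each $\ell$, choose $\omega_\ell\in[\kappa\sqrt\ell+1,\kappa\sqrt\ell+8]$ with $\omega_\ell\log p\in\pi+2\pi\ZZ$. For $\vartheta\in[-1,1]$ the frequency $\omega=\omega_\ell+\vartheta/\log p$ lies in the range \eqref{Window}, and
\begin{equation}
\label{Sign}
-p^{-\ii k\omega}=\ee^{-\ii k\vartheta}\qquad\text{for all odd }k\,.
\end{equation}
This identity is the only place where the sign of the nonlinearity enters.

\subsection{The fixed-point argument}
It remains to choose $\ell$ and, last of all, the dimension.
\begin{proposition}
\label{FixedPoint}
Let $\ell$ be large enough, and let $\Lap$ be given by Proposition \ref{Realization} with $\varepsilon$ small enough in terms of $\ell$. Then there are $\omega>0$ and a real $V\in\fX$ such that $V=-G(V^p)$ and the coefficient of $\ee^{\ii\theta}z$ in $V$ is not zero.
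\end{proposition}
\begin{proof}
We call $(\pm1,z)$ the \emph{principal} indices and write $\cI'$ for the rest of $\cI$. Let $\mathcal C$ be the closed, bounded and convex set of triples $(\beta,h,\vartheta)$, where $\beta\in\CC^\cI$, $h\in\fX$ is real, and
\begin{equation*}
\beta_{-k,\mu}=\overline{\beta_{k,\mu}}\,,\qquad\beta_{\pm1,z}=1\,,\qquad\sum_{\cI'}|\beta_{k,\mu}|\leq x_0\,,\qquad\|h\|\leq\delta_0\,,\qquad|\vartheta|\leq1\,.
\end{equation*}
For such a triple, let $\omega=\omega_\ell+\vartheta/\log p$ and
\begin{equation*}
U_0=\sum_\cI\beta_{k,\mu}E_k\mu\,,\qquad U=U_0+h\,,
\end{equation*}
so that $\|U_0\|,\|U\|\leq4$. We define $\beta'$ and $h'$ by
\begin{equation}
\label{Image}
\beta'_{k,\mu}=-c_*^{-1}\Phi_{k,\mu}(U^p)\,,\qquad-\frac{G(U^p)}{c_*\cN}=\sum_\cI\beta'_{k,\mu}E_k\mu+h'\,.
\end{equation}
By Propositions \ref{Inverse} and \ref{FiniteRank}(i) and by \eqref{DeltaJ}, we have $\|h'\|\leq\delta_0$ if $\ell$ is large and then $\varepsilon$ is small.
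\par\medskip
Next, $\|U^p-U_0^p\|\leq p\,4^{p-1}\delta_0$. We expand $U_0^p$ into a bounded number of terms and apply Proposition \ref{FiniteRank}(i),(iii) together with \eqref{DeltaJ} and \eqref{Sign}. For large $\ell$ this gives
\begin{equation*}
\sum_{(k,\mu)\in\cI}\Big|\ee^{\ii k\vartheta}\beta'_{k,\mu}-\sum\mathfrak m\prod_{i=1}^p\beta_{k_i,\mu_i}\Big|\leq e_1\,,
\end{equation*}
where the inner sum runs over the $p$-tuples in $\cI$ that produce $(k,\mu)$. Since $\frac12-\sigma\geq\frac18$, formula \eqref{Multiplier} shows that $0<\mathfrak m\leq1$ in all cases, that $\mathfrak m\leq\ee^{-\kappa^2}$ if $|k|\geq3$, and that $\mathfrak m\leq p^{-2}$ whenever $(k,\mu)\in\cI'$.
\par
There are $2^p$ tuples of principal indices. Exactly $b_0$ of them produce $(1,z)$, each with $\mathfrak m=1$. Those that produce an index in $\cI'$ have $|k|\geq3$. For all remaining tuples, the sum of $\prod_i|\beta_{k_i,\mu_i}|$ is at most $e_0$. Therefore
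\begin{equation}
\label{Invariance}
|\ee^{\ii\vartheta}\beta'_{1,z}-b_0|\leq e_0+e_1\,,\qquad\sum_{\cI'}|\beta'_{k,\mu}|\leq2^p\ee^{-\kappa^2}+p^{-2}e_0+e_1\,.
\end{equation}
By \eqref{Constants}, we have $|\beta'_{1,z}|\geq b_0-e_0-e_1\geq1$ and $|\arg(\ee^{\ii\vartheta}\beta'_{1,z})|\leq\pi/6$. We now put $\beta''_{\pm1,z}=1$ and
\begin{equation*}
\beta''_{k,\mu}=\frac{\beta'_{k,\mu}}{|\beta'_{1,z}|}\quad\text{on }\cI'\,,\qquad h''=\frac{h'}{|\beta'_{1,z}|}\,,\qquad\vartheta''=\arg\big(\ee^{\ii\vartheta}\beta'_{1,z}\big)\,.
\end{equation*}
By \eqref{Constants} and \eqref{Invariance}, the map $(\beta,h,\vartheta)\mapsto(\beta'',h'',\vartheta'')$ sends $\mathcal C$ into itself. It is continuous. Its image is relatively compact, because $G$ is compact and norm continuous in $\omega$ and $\cI$ is finite. Schauder's theorem provides a fixed point.
\par\medskip
At the fixed point, $\vartheta''=\vartheta$ means that $\beta'_{1,z}$ is real and positive. So \eqref{Image} becomes
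\begin{equation*}
-G(U^p)=\alpha U\,,\qquad\alpha=c_*\cN\beta'_{1,z}>0\,,
\end{equation*}
and $V=\alpha^{-1/(p-1)}U$ solves $V=-G(V^p)$. By Proposition \ref{FiniteRank}(ii), the coefficient of $\ee^{\ii\theta}z$ in $G(U^p)$ has modulus at least $c_\ell c_*-4^pC_\ell\varepsilon$. This is positive for small $\varepsilon$.
\end{proof}

\subsection{Proof of existence of the profile}
We now evaluate the formal solution.
\begin{proof}[Proof of Theorem \ref{Profile}(i)]
Fix $\ell$ and $\varepsilon$ as in Proposition \ref{FixedPoint}, and let $d_{p,R}$ be the dimension from Proposition \ref{Realization}. The norms $\|f\|_{(j)}=\sum(1+|k|)^j|f_{k,M}|$ are submultiplicative. Since $DG$ is bounded and preserves $k$, we have $\|Gf\|_{(j+2)}\leq C\|f\|_{(j)}$. By induction, $V=-G(V^p)$ satisfies $\|V\|_{(j)}<\infty$ for all $j$. Moreover, $DV$ and $\Lap V$ are given by absolutely convergent series, and
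\begin{equation}
\label{Formal}
(D-\Lap)V+V^p=0\,.
\end{equation}
We define
\begin{equation*}
v(\tau,\xi)=\sum_{k,M}V_{k,M}\,\ee^{\ii k\omega\tau}M(\xi)\,.
\end{equation*}
By Proposition \ref{Realization}(iii), this series and all its $\tau$-derivatives converge uniformly on the complex ball $|\xi|\leq R+1$. So $v$ is smooth on $\RR\times\overline{\BB^d_R}$, analytic in $\xi$, and may be differentiated term by term. It is real for real $\xi$. As only odd $k$ occur, it changes sign under $\tau\mapsto\tau+\tau_0$ with $\tau_0=\pi/\omega$.
\par
Evaluation is multiplicative. Hence \eqref{Formal}, Proposition \ref{Realization}(i) and \eqref{Triangular} with $\lambda=s_p+\ii k\omega$ show that $(\pd_t^2-\Delta_x)\psi^*+(\psi^*)^p=0$. Here we used $ps_p=s_p+2$.
\par
The only odd monomial of degree $\ell$ is $z$. So the Taylor term of degree $\ell$ of $v(\tau,\,.\,)$ at the origin is $z(\xi)\sum_kV_{k,z}\ee^{\ii k\omega\tau}$. As $V_{1,z}\neq0$, the function $v$ does not vanish identically on $\RR\times\BB^d_1$. For $d>d_{p,R}$ we let $v$ be independent of the additional variables.
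\end{proof}

\section{Stability analysis of the blowup}
In this section $d,p,R$ and the profile $v$ are fixed, and constants may depend on them. For a function $\psi$ on $\Omega^{1,d}_R(1)$ we put
\begin{equation*}
u_{j+1}(\tau,\xi)=\ee^{-(s_p+j)\tau}(\pd_t^j\psi-\pd_t^j\psi^*)(1-\ee^{-\tau},\ee^{-\tau}\xi)\,,\qquad j=0,1\,.
\end{equation*}
In terms of $\mathbf u=(u_1,u_2)$, Eq.~\eqref{NLW} reads
\begin{equation}
\label{Evolution}
\pd_\tau\mathbf u=\mathbf L\mathbf u+\mathbf V(\tau)\mathbf u+\mathbf N(\tau,\mathbf u)\,,
\end{equation}
where
\begin{gather*}
\mathbf L\mathbf u=\begin{bmatrix}-s_pu_1-\xi\cdot\nabla u_1+u_2\\\Delta u_1-(s_p+1)u_2-\xi\cdot\nabla u_2\end{bmatrix}\,,\qquad
\mathbf V(\tau)\mathbf u=\begin{bmatrix}0\\-pv^{p-1}u_1\end{bmatrix}\,,\\
\mathbf N(\tau,\mathbf u)=\begin{bmatrix}0\\-(v+u_1)^p+v^p+pv^{p-1}u_1-m\ee^{-2\tau}(v+u_1)\end{bmatrix}\,.
\end{gather*}

\subsection{The linearized period map}
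We use the following case of \cite[Theorem 2.1]{Ost}. For every integer $r>\frac d2$, the closure in $\fH^r$ of $\mathbf L$ with domain $C^\infty(\overline{\BB^d_R})^2$ generates a strongly continuous semigroup $\mathbf S$, and for every $\varepsilon\in(0,\frac12)$,
\begin{equation}
\label{Semigroup}
\|\mathbf S(\tau)\|_{\fH^r\to\fH^r}\leq C_{r,\varepsilon}\,\ee^{(-s_p+\varepsilon)\tau}\,,\qquad\tau\geq0\,.
\end{equation}
The semigroups for different $r$ agree on smooth data by uniqueness, and hence are restrictions of one another. The potential $\mathbf V(\tau)$ has period $\tau_0$. Let $\mathbf M$ be the solution operator of $\pd_\tau\mathbf u=(\mathbf L+\mathbf V(\tau))\mathbf u$ over the interval $[0,\tau_0]$.
\begin{lemma}
\label{Dichotomy}
Let $r>\frac d2$ be an integer. There are $\eta\in(0,s_p)$, numbers $0<q_1<\ee^{-\eta\tau_0}<q_2$, and a real projection $\mathbf P$ of finite rank on $\fH^r$ which commutes with $\mathbf M$ and has range in $C^\infty(\overline{\BB^d_R})^2$, such that $\mathbf M$ is invertible on this range and
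\begin{equation*}
\|\mathbf M^n(\mathbf I-\mathbf P)\|\lesssim q_1^n\,,\qquad\|\mathbf M^{-n}\mathbf P\|\lesssim q_2^{-n}\,,\qquad n\geq0\,.
\end{equation*}
\end{lemma}
\begin{proof}
We complexify the spaces. The operators $\mathbf V(\tau):\fH^r\to\fH^{r+1}$ are bounded and continuous in $\tau$. By Duhamel's formula, $\mathbf K=\mathbf M-\mathbf S(\tau_0)$ is bounded from $\fH^r$ to $\fH^{r+1}$, and so it is compact on $\fH^r$. By \eqref{Semigroup} and the analytic Fredholm theorem, the spectrum of $\mathbf M$ in $|\zeta|>\ee^{-s_p\tau_0}$ consists of isolated eigenvalues of finite algebraic multiplicity.
\par
Choose $\eta\in(0,s_p)$ such that none of them has modulus $\ee^{-\eta\tau_0}$, and let $\mathbf P$ be the Riesz projection for those of larger modulus. It is real, and the bounds follow from the spectral radius formula. If $\zeta$ is such an eigenvalue and $(\zeta-\mathbf M)\mathbf f=\mathbf g$ is smooth, then $\mathbf f=(\zeta-\mathbf S(\tau_0))^{-1}(\mathbf K\mathbf f+\mathbf g)\in\fH^{r+1}$. Iterating in $r$ and along Jordan chains shows that all generalized eigenvectors are smooth.
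\end{proof}

\subsection{Nonlinear flow near the blowup solution}
The expanding directions are removed by adjusting the data.
\begin{proof}[Proof of Theorem \ref{Profile}(ii)]
Let $\mathfrak U$ and $\mathfrak S$ be the range and the kernel of $\mathbf P$. Since $H^r(\BB^d_R)$ is an algebra, Picard iteration solves \eqref{Evolution} on $[n\tau_0,(n+1)\tau_0]$ whenever $|m|$ and $\|\mathbf u(n\tau_0)\|_{\fH^r}$ are small, uniformly in $n$. For $\mathbf u_n=\mathbf u(n\tau_0)$, Gr\"onwall's inequality gives
\begin{equation}
\label{Recursion}
\mathbf u_{n+1}=\mathbf M\mathbf u_n+\mathbf R_n(\mathbf u_n)\,,
\end{equation}
where $\|\mathbf R_n(\mathbf 0)\|_{\fH^r}\lesssim|m|\ee^{-2n\tau_0}$ and $\mathbf R_n$ has Lipschitz constant $O(|m|+\varrho)$ on a ball of small radius $\varrho$. For $\mathbf f\in\mathfrak S$ we consider the equation
\begin{equation*}
\mathbf u_n=\mathbf M^n\mathbf f+\sum_{j=0}^{n-1}\mathbf M^{n-1-j}(\mathbf I-\mathbf P)\mathbf R_j(\mathbf u_j)-\sum_{j=n}^\infty\mathbf M^{n-1-j}\mathbf P\,\mathbf R_j(\mathbf u_j)
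\end{equation*}
in the space of sequences with norm $\sup_n\ee^{\eta n\tau_0}\|\mathbf u_n\|_{\fH^r}$. By Lemma \ref{Dichotomy} and $\eta<2$, the right-hand side is a contraction of the ball of radius $\varrho$ if $\varrho$ and then $\delta$ are small. The fixed point has norm $O(\|\mathbf f\|_{\fH^r}+|m|)$ and depends Lipschitz continuously on $\mathbf f$. It solves \eqref{Recursion}, and $\mathbf h=\mathbf u_0-\mathbf f$ belongs to $\mathfrak U$.
\par
We obtain a global solution of \eqref{Evolution} with $\|\mathbf u(\tau)\|_{\fH^r}\lesssim\ee^{-\eta\tau}(\|\mathbf f\|_{\fH^r}+|m|)$, which is the asserted estimate. If $\mathbf f$ is smooth, then so is $\mathbf u_0$. Both $\mathbf V$ and $\mathbf N$ map $\fH^r$ continuously to $\fH^{r+1}$ for every $r>\frac d2$. Thus Duhamel's formula shows that $\mathbf u$ is continuous with values in every $\fH^r$, and \eqref{Evolution} gives smoothness in $\tau$.
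\end{proof}

\subsection{Proof of blowup from compactly supported data}
The main theorem now follows by scaling and localization.
\begin{proof}[Proof of Theorem \ref{Main}]
Let $d_p=d_{p,2}$, $d\geq d_p$ and $m\in\RR$. Fix an integer $r>\frac d2$, take $\delta$ from Theorem \ref{Profile}(ii) with $R=2$, and choose $T>0$ with $T^2|m|\leq\delta$. With $\mathbf f=\mathbf 0$ we obtain a smooth solution $\widetilde\psi$ in $\Omega^{1,d}_2(1)$ for the mass parameter $T^2m$. By Sobolev embedding,
\begin{equation*}
(1-t)^{s_p}\|\widetilde\psi(t,\,.\,)\|_{L^\infty(\BB^d_{1-t})}=\big\|v\big(\log\tfrac1{1-t},\,.\,\big)\big\|_{L^\infty(\BB^d_1)}+O\big((1-t)^\eta\big)\,.
\end{equation*}
The first term on the right is bounded, periodic in $\log\frac1{1-t}$, and not identically zero. So the rescaling $\psi=\widetilde\psi^{\,T}$ from \eqref{Scaling} solves Eq.~\eqref{NLW} in $\Omega^{1,d}_2(T)$ and has the asserted growth.
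\par
We multiply its data by a function in $C_c^\infty(\BB^d_{2T})$ that equals one on $\overline{\BB^d_T}$ and call the result $(f,g)$. By the local energy estimate, any $C^2$ solution with these data coincides with $\psi$ in $\Omega^{1,d}_1(T)$. Since $\psi$ is unbounded there, no such solution exists on $[0,T]\times\RR^d$.
\end{proof}

\appendix
\section{Estimates for the weights}
We collect the properties of the sequences from Definition \ref{Weights} that were used in Section \ref{SecFree}.
\begin{lemma}
\label{WeightLemma}
The following holds as $\ell\to\infty$.
\begin{enumerate}[label=(\roman*),itemsep=.3em]
\item We have $\gamma_n\lesssim\gamma_{n_-}\ee^{-c(n-n_-)^2/\ell}$ for $0\leq n\leq\ell/2$.
\item We have $\gamma_{n'}\lesssim\gamma_n$ for $\ell/2\leq n\leq n'\leq n_+$, and $\tilde\gamma_n\lesssim\tilde\gamma_{n'}$ for $n_+\leq n\leq n'$.
\item Uniformly for bounded $X$ with $X\sqrt\ell\in\ZZ$,
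\begin{equation*}
\log\frac{\gamma_{n_-+X\sqrt\ell}}{\gamma_{n_-}}=-\frac{bp}2X^2+o(1)\,,\qquad\log\frac{\gamma_{n_++X\sqrt\ell}}{\gamma_{n_+}}=\frac b{2p}X^2+o(1)\,.
\end{equation*}
\item The probability measures $\sum_{n\leq\ell/2}\pi_n\delta_{X_n}$ converge weakly to the centred Gaussian law of variance $1/(bp)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Uniformly in $n\geq1$,
\begin{equation}
\label{Ratio}
\log\frac{\gamma_n}{\gamma_{n-1}}=F\Big(\frac n\ell\Big)+O(\ell^{-1})\,,\qquad F(x)=\log\frac{(1+2x)^2}{Ax}\,.
\end{equation}
By the choice of $A$, the zeros of $F$ are $x_-=\frac1{2p}$ and $x_+=\frac p2$. The function $F$ is negative between them and positive elsewhere. From $F'(x)=\frac{2x-1}{x(1+2x)}$ we get $F'(x_-)=-bp$ and $F'(x_+)=b/p$. In particular, $F(x)/(x_--x)$ is bounded below by a positive constant on $(0,\frac12]$.
\par
The errors in \eqref{Ratio} add up to $O(1)$ over $n\leq n_K$, and $n_K\geq2n_+$. Summing \eqref{Ratio} therefore gives (i) and (ii), since $\tilde\gamma_n$ increases beyond $n_K$. Taylor expansion of $F$ at $x_\pm$ gives (iii). Finally, (iv) follows from (i) and (iii) by dominated convergence for the Riemann sums.
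\end{proof}

\end{document}
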